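# Gibbs expectations at cost √κ·ε⁻², up to subpolynomial factors

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $U\in C^2(\mathbb R^d)$ satisfy $\alpha I\preceq\nabla^2U\preceq LI$ with $\alpha>0$. Put $\kappa=L/\alpha$ and $\pi\propto e^{-U}$. We are given a point $x_0$ with $|x_0-x_*|^2\le d/\alpha$, where $x_*$ minimizes $U$. For a 1-Lipschitz $f$ and $\varepsilon\in(0,1]$, we want an estimator $\hat f$ with

$$\|\hat f-\pi(f)\|_{L^2}\le \varepsilon/\sqrt\alpha. \tag{1}$$

The cost is the number of evaluations of $\nabla U$.

### Previous results

- Egéa and Panloup [1] achieve (1) with a multilevel pathwise average at cost $O(\kappa^2d\,\varepsilon^{-2}\log^3(d/\varepsilon))$. A condition on third derivatives removes the logarithm.
- Chada, Leimkuhler, Paulin and Whalley [2] obtain $O(d^{1/4}\varepsilon^{-2})$ for fixed conditioning, under stronger smoothness assumptions.
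- Chen, Chewi, Lu and Zhang [3] and Yuan, Guo and Chen [4] sample from a warm start at cost $\widetilde O(\sqrt\kappa\,d^{1/4})$.
- OpenAI [5] samples at cost $d^{o(1)}$ when $\kappa=2$. Building on this, Guo et al. [6] sample to accuracy $\delta$ at cost $\kappa\,(d\kappa/\delta)^{o(1)}$.

Under our assumptions, the best costs per effective sample known to me are therefore about $\sqrt\kappa\,d^{1/4}$ and $\kappa\,d^{o(1)}$. Problem (1) uses about $\varepsilon^{-2}$ such samples. We obtain the square root of $\kappa$ and the subpolynomial dependence on $d$ simultaneously, and we prove a matching lower bound for estimation.

### New results

**Theorem 1 (estimation).** For every $\nu>0$ there is an algorithm that achieves (1) using, on every run, at most

$$C_\nu\,\big(\kappa+\sqrt\kappa\,\varepsilon^{-2}\big)\,(d\kappa/\varepsilon)^\nu$$

gradient evaluations. The same bound holds for the number of Gaussian draws and vector operations. The estimator is a clipped average of $f$ over $\lceil4\varepsilon^{-2}\rceil$ points of one Markov chain.

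**Theorem 2 (sampling from a warm start).** For every $\nu>0$, given one draw from a law $\mu_0$ with $1+\chi^2(\mu_0\|\pi)\le\Gamma$, one can sample from $\pi$ within total variation $\delta\in(0,1)$ using at most $C_\nu\sqrt\kappa\,(d\kappa\Gamma/\delta)^\nu$ gradient evaluations.

**Theorem 3 (lower bound).** There are universal $c,C>0$ such that the following holds for $\kappa\ge2$, $\varepsilon\le1$ and $d\ge C\kappa\varepsilon^{-2}$. Any randomized adaptive algorithm that achieves (1) for $f(x)=|x|$ and all admissible quadratic $U$ with $x_*=0$ needs a budget of at least $c\sqrt\kappa\,\varepsilon^{-2}$ queries to $(U,\nabla U)$.

So for $\varepsilon\le\kappa^{-1/4}$ and $d\ge C\kappa\varepsilon^{-2}$, the complexity of (1) is $\sqrt\kappa\,\varepsilon^{-2}$ up to a factor $(d\kappa/\varepsilon)^{o(1)}$. For example, take $d=\kappa^3$ and $\varepsilon=\kappa^{-1/2}$. Up to subpolynomial factors, [1] costs $\kappa^6$, the better of [3, 4, 6] costs $\kappa^2$, and Theorem 1 costs the optimal $\kappa^{3/2}$.

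There are three limitations.

- The additive term $\kappa$ pays for the first sample, and I do not know whether it is necessary.
- If $d,\kappa$ are fixed and $\varepsilon\to0$, the factor $\varepsilon^{-\nu}$ is worse than the logarithms in earlier bounds.
- The constants $C_\nu$ are very large.

### Method

The proximal sampler [10] draws $x$ given a noisy observation $y$, then adds Gaussian noise of variance $h$ to $x$. At stationarity, the residual $(x-y)/\sqrt h$ is a standard Gaussian vector independent of $x$. **We reuse this residual as the Gaussian seed of the next conditional draw.** It then acts as a momentum.

Section 5 shows that this accelerates the chain, provided the difference between residual and seed has covariance bounded by the local Hessian of the smoothed potential. That bound holds when the conditional sampler returns its seed plus an average of gradients evaluated at correctly distributed points. Sections 3 and 4 construct such a sampler at subpolynomial cost.

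The construction follows the architecture of [5]: Appell polynomial estimates, Gaussian transport, a stationary centering flow, and recursive evaluation of noisy means. The sampling theorem of [5] controls the law of the output, which is not enough here, so we give a self-contained construction with the extra structure. The convergence proof uses the modified $L^2$ method of [11], sharpened in [12] and applied in discrete time in [3]. The lower bound uses the Wishart conditioning argument of [8, 9].

## 2. Preliminaries

In Sections 2–6 we rescale so that $L=1$ and $\alpha=1/\kappa$. Write $\gamma=\mathcal N(0,I)$. The letter $\xi$ denotes a fresh draw from $\gamma$.

We use the following standard facts.

- A law whose potential has Hessian at least $I/t$ satisfies the Poincaré inequality $\operatorname{Var}\phi\le t\,\mathbb E|\nabla\phi|^2$. Also, $\mathbb E_\pi|X-x_*|^2\le d\kappa$.
- $W_2^2$ is convex under mixtures, and $W_2$ is subadditive over independent sums.
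- After convolution with $\mathcal N(0,tI)$, two laws are within total variation $W_2/\sqrt t$, where $W_2$ is their original distance.

**Asymptotic conventions.** Fix $\nu\in(0,1)$, and let $D\ge\max(d,\kappa)$ be large. A quantity is *mild* if it is at most $D^{o(1)}$. It is *negligible* if it is $O(D^{-K})$ for every fixed $K$. We write $X\simeq X'$ if $\|X-X'\|_{L^2}$ is negligible. These estimates are uniform in $U,d,\kappa$ and in the stated ranges of scales. They may depend on $\nu$ and on fixed integers $K,i$.

$C$ denotes a universal constant, and $C_j$ a constant depending only on $j$. Section 3 uses interpolation of order $k$, and for each $k$ only finitely many constants $C_k$ occur. Let $k=k(D)\to\infty$ so slowly that all of them are at most $\log D$, and $k\le\log\log D$. Put

$$\Lambda=\lceil D^{1/\sqrt k}\rceil,\qquad\lambda=(\log D)/\Lambda .$$

Then $\Lambda$ and $(\log D)^{Ck}$ are mild, and $((\log D)^C/\Lambda)^k$ is negligible.

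**Tensors.** Let $|T|$ be the Hilbert–Schmidt norm. If $T$ has order at least two, let $|T|_*$ be the largest Hilbert–Schmidt norm obtained by inserting a unit vector into one slot of $T$. For a contraction $S\cdot T$ over a single pair of indices,

$$|S\cdot T|\le|S|\,|T|_*,\qquad |S\cdot T|_*\le|S|_*|T|_*. \tag{2}$$

The first inequality is the definition of an operator norm. The second follows by inserting a unit vector into either factor. If $T$ has a slot of dimension $d$, then $|T|\le\sqrt d\,|T|_*$.

**Smoothing.** Let $X\sim\pi$ and $Y_t=X+B_t$, with $B$ an independent Brownian motion. Let $\pi_t=e^{-V_t}$ be the density of $Y_t$, and $g_t=\nabla V_t$. For $t\le\eta$, let $\mathsf p_{t|\eta}(y)$ be the law of $Y_t$ given $Y_\eta=y$. These kernels compose, by the Markov property. Put $\Sigma_t(y)=\operatorname{Cov}(\nabla U(X)\mid Y_t=y)$.

**Lemma 4.** For $0<t\le1/2$, we have $g_t(y)=\mathbb E[\nabla U(X)\mid Y_t=y]$, and

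$$\tfrac\alpha2I\preceq\nabla^2V_t\preceq I,\qquad\Sigma_t\preceq\nabla^2V_t,\qquad\|g_t\|_{L^2(\pi_t)}\le\sqrt d,\qquad|\nabla^jg_t|_*\le j!\,t^{(1-j)/2}\quad(j\ge1).$$

*Proof.* Differentiating the convolution gives the formula for $g_t$, and $\nabla^2V_t=\mathbb E[\nabla^2U(X)\mid Y_t]-\Sigma_t$. The law $\mu=\mathsf p_{0|t}(y)$ has Poincaré constant at most $t$, so

$$\Sigma_t\preceq t\,\mathbb E_\mu(\nabla^2U)^2\preceq\tfrac12\mathbb E_\mu\nabla^2U.$$

This gives the matrix inequalities. Integration by parts gives $\mathbb E|g_t|^2=\mathbb E\Delta V_t\le d$.

Replacing $y$ by $y+ta$ tilts $\mu$ by $e^{a\cdot x}$. For a symmetric tensor $T$ of order $j$, define

$$Q(x)=\Big\langle T,\nabla_a^j\big(e^{a\cdot x}/\mathbb E_\mu e^{a\cdot X}\big)\big|_{a=0}\Big\rangle.$$

Then $\mathbb E_\mu\nabla^lQ=0$ for $l<j$, and $\nabla^jQ=j!\,T$. Applying Poincaré $j$ times gives $\|Q\|_{L^2(\mu)}\le j!\,t^{j/2}|T|$. For a unit vector $e$,

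$$\langle T,\nabla^j(e\cdot g_t)\rangle=t^{-j}\operatorname{Cov}_\mu(e\cdot\nabla U,Q)\le j!\,t^{(1-j)/2}|T|.$$

The tensor $\nabla^jg_t$ is symmetric, so this covers every slot. ∎

## 3. A finite system of equations at exactly distributed points

**Proposition 5.** Fix $K$. Let $D^{-K}\le\eta\le D^{-\nu}$ and $D^{\nu/3}\le b\le D^\nu$. Let $(Y,Z,G)\sim\pi_\eta\otimes\gamma\otimes\gamma$, and put $\rho=2^{-1/2}$.

There are at most $\Lambda^2$ random vectors $X_a$, called nodes. They are functions of $(Y,Z,G)$, they satisfy $X_a\sim\pi_{t_a}$ with $t_a\in[\eta/2,\eta]$, and they have the following properties.

**(i)** For some scalars with $0\le p_a\le\rho$ and $\sum_{a'}|m_{aa'}|\le\Lambda^3/b$,

$$X_a\simeq Y+\sqrt\eta\,(p_aZ+p_a'G)+\sum_{a'}m_{aa'}\,g_{t_{a'}}(X_{a'}).$$

**(ii)** The nodes $X_0,\dots,X_k$ have $t_j=\eta/2$, $p_j=\rho$, and law $\mathsf p_{\eta/2|\eta}(Y)$ given $Y$. There is $G'\sim\gamma$, independent of $Y$, such that

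$$b\sqrt\eta\,G+\sum_{j=0}^kw_j\,g_{\eta/2}(X_j)\simeq g_\eta(Y)+b\sqrt\eta\,G'.$$

The weights depend only on $k,\Lambda$, and satisfy $\sum_jw_j=1$ and $\sum_{j\ge1}|w_j|\le\lambda$.

**(iii)** There is a probability vector $(q_a)$, supported on nodes whose law given $Y$ is $\mathsf p_{t_a|\eta}(Y)$, such that

$$X_0\simeq Y+\sqrt{\eta/2}\,Z-\frac\eta2\sum_aq_a\,g_{t_a}(X_a).$$

All scalar coefficients are independent of $U$.

*Proof.* Within this proof, measure lengths in units of $\sqrt\eta$. Then $Y\sim\pi_1$, and for $t\in[1/2,1]$ Lemma 4 gives

$$|\nabla^jg_t|_*\le C_j\eta\quad(j\ge1),\qquad\|g_t\|_{L^2(\pi_t)}\le\sqrt d. \tag{3}$$

Put $s=b\eta\in[D^{-K},1]$.

**Step 1: Sobolev estimates.** Consider a law $e^{-H}$ with $\sup|\nabla^jH|_*\le C_j$ for $j\ge2$. This includes products of $\pi_t$ and $\gamma$. For a tensor field $u$, let $\|u\|_j=\sum_{l\le j}\|\nabla^lu\|_{L^2(e^{-H})}$. All fields below are smooth, with derivatives of polynomial growth.

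The operator $\nabla$ appends an index. Its adjoint $\nabla^*u=-\operatorname{div}u+\nabla H\cdot u$ contracts the last index. Integration by parts and differentiation give

$$\|\nabla^*u\|_0^2\le\|\nabla u\|_0^2+C\|u\|_0^2,\qquad\partial_l\nabla^*u=\nabla^*\partial_lu+(\partial_l\nabla H)\cdot u.$$

By (2), the Leibniz rule and induction, for any matrix field $M$,

$$\|Mu\|_j\le C_j\max_{l\le j}\sup|\nabla^lM|_*\;\|u\|_j,\qquad\|\nabla^*u\|_j\le C_j\|u\|_{j+1}. \tag{4}$$

These constants do not depend on the dimension. By (3), $\|g_t\|_j\le C_j\sqrt d$.

**Step 2: transport.** For $0\le r\le\rho$, put $t=1-r^2$ and solve

$$\dot z_r=-g_t(x_r),\qquad x_r=y+rz_r,\qquad z_0=Z. \tag{5}$$

The density $n_r(z)=\gamma(z)\pi_t(y+rz)/\pi_1(y)$ satisfies $\partial_rn_r=\operatorname{div}_z(n_r\,g_t(y+rz))$. Indeed, by the heat equation both sides equal $\gamma(z)(z\cdot\nabla\pi_t-r\Delta\pi_t)/\pi_1(y)$. So $n_r$ is the density of $z_r$. Consequently:

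- for fixed $y$, $x_r\sim\mathsf p_{t|1}(y)$;
- for $y=Y$, $(x_r,z_r)\sim\pi_t\otimes\gamma$.

We claim that, for $y=Y$,

$$\Big\|\frac{d^j}{dr^j}g_t(x_r)\Big\|_{L^2}\le C_j\sqrt d. \tag{6}$$

Work in the variables $(x,z)$, with adjoints taken in $L^2(\pi_t\otimes\gamma)$. Define

$$\mathcal H=\nabla_z^*\nabla_x-\nabla_x^*\nabla_z,\quad\mathcal L=\nabla_x^*\nabla_x,\quad E=\partial_r-r\Delta_x,\quad E'=\pi_t^{-1}(\partial_r+r\Delta_x)\pi_t.$$

The derivative along (5) is

$$\mathsf D=\partial_r+(z-rg_t)\cdot\nabla_x-g_t\cdot\nabla_z=E+\mathcal H-r\mathcal L=E'+\mathcal H+r\mathcal L.$$

The operator $E$ commutes with $\nabla_x,\nabla_z,\nabla_z^*$. The operator $E'$ commutes with $\nabla_x^*=-\pi_t^{-1}\operatorname{div}_x\pi_t$. Since $E'1=0$ and $(g_t)_l=\partial_{x_l}^*1$, we also have $E'g_t=0$.

Call $\nabla_x,\nabla_z,\nabla_x^*,\nabla_z^*$ letters. We have shown that $\mathsf Dg_t=(\mathcal H+r\mathcal L)g_t$, and that $[\mathsf D,O]=[\mathcal H\pm r\mathcal L,O]$ for each letter $O$. By induction, $\mathsf D^jg_t$ is a combination of words in the letters, applied to $g_t$. The words and their coefficients, which are polynomials in $r$, depend only on $j$. Now (4) proves (6).

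**Step 3: centering.** Write the inverse of the map $Z\mapsto z_\rho$ as $z\mapsto z+\Psi(y,z)$. Thus $\Psi=\int_0^\rho g_t(x_r)\,dr$, along the solution with $z_\rho=z$.

Differentiate the integral form of (5) repeatedly, with respect to $y$ and either the initial or the terminal value. Each term of the chain rule is built from successive single contractions. So (2), (3), Grönwall's lemma and induction give

$$|\nabla^jx_r|_*+|\nabla^jz_r|_*\le C_j,\qquad|\nabla^j\Psi|_*\le C_j\eta\qquad(j\ge1).$$

Define

$$M(y,Z)=(\partial_y\Psi)(y,z_\rho),\qquad F(y,Z)=g_{1/2}(x_\rho).$$

Then $|\nabla_Z^jM|_*\le C_j\eta$ for $j\ge0$.

For a test function $\phi$, the integral $\int\phi(z+\Psi(y,z))\,n_\rho(z)\,dz=\gamma(\phi)$ does not depend on $y$. Differentiating it in $y_l$ gives

$$\nabla_Z^*(Me_l)=(F-g_1(y))_l. \tag{7}$$

For fixed $y$, consider the flow

$$\dot Z_\tau=-s^{-1}MG_\tau,\qquad\dot G_\tau=s^{-1}(F-g_1(y)),\qquad(Z_0,G_0)=(Z,G). \tag{8}$$

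Its vector field is smooth with linear growth. By (7), its generator is

$$\mathcal C\phi=s^{-1}\big[\nabla_Z^*(M\nabla_G\phi)-\nabla_G^*(M^\top\nabla_Z\phi)\big].$$

Hence the flow preserves $\gamma\otimes\gamma$. By (4), $\|\mathcal C\phi\|_j\le C_jb^{-1}\|\phi\|_{j+2}$. Apply this to $F$ and $MG$, and average over $y=Y$. Along (8),

$$\|\partial_\tau^jF\|_{L^2}+\|\partial_\tau^j(MG)\|_{L^2}\le C_jb^{-j}\sqrt d. \tag{9}$$

**Step 4: expressing $MG$ through gradients.** For $0\le j\le k$, let $(Z^j,G^j)$ be the state of (8) at time $j\Lambda$. Let $(x_r^j,z_r^j)$ solve (5) from $(Y,Z^j)$, and set $X_j=x_\rho^j$. Then $(X_j,z_\rho^j,G^j)\sim\pi_{1/2}\otimes\gamma\otimes\gamma$.

Keep $z_\rho^j$ fixed, and solve the Hamiltonian equation

$$\ddot\chi_j(\theta)=-g_{1/2}(\chi_j(\theta)),\qquad\chi_j(0)=X_j,\qquad\dot\chi_j(0)=G^j.$$

This flow preserves the product law, and its generator is $\nabla_G^*\nabla_x-\nabla_x^*\nabla_G$. Put $\psi_j(\theta)=\Psi(\chi_j(\theta)-\rho z_\rho^j,z_\rho^j)$. By (4),

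$$\|\partial_\theta^l\psi_j\|_{L^2}+\|\partial_\theta^lg_{1/2}(\chi_j)\|_{L^2}\le C_l\sqrt d. \tag{10}$$

Moreover, $\psi_j'(0)$ is the value of $MG$ at time $j\Lambda$.

For $\theta_l=l/\Lambda$ with $0\le l\le k$, let $x_r^{jl}$ be the transport curve ending at $(\chi_j(\theta_l),z_\rho^j)$. This endpoint has law $\pi_{1/2}\otimes\gamma$ and the transport is a bijection, so $x_r^{jl}\sim\pi_{1-r^2}$.

**Step 5: discretization.** Omit the subscript of $g$ along transport curves. The following identities are exact:

$$\begin{aligned}
&\psi_j(\theta_l)=\int_0^\rho g(x_r^{jl})\,dr,\qquad(MG)_{j\Lambda}=\psi_j'(0),\qquad F_{j\Lambda}=g_{1/2}(X_j),\\
&Z^j=Z-\frac1s\int_0^{j\Lambda}(MG)_\tau\,d\tau,\qquad G^j=G+\frac1s\int_0^{j\Lambda}(F_\tau-g_1(Y))\,d\tau,\\
&z_r^j=Z^j-\int_0^rg(x_{r'}^j)\,dr',\qquad x_r^j=Y+rz_r^j,\\
&\chi_j(\theta_l)=X_j+\theta_lG^j-\int_0^{\theta_l}(\theta_l-\theta)\,g_{1/2}(\chi_j(\theta))\,d\theta,\\
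&x_r^{jl}=\chi_j(\theta_l)-(\rho-r)z_\rho^j+r\int_r^\rho g(x_{r'}^{jl})\,dr'.
\end{aligned}$$

Replace the vector-valued functions under the integrals, and $\psi_j$ in $\psi_j'(0)$, by Lagrange interpolants:

- in $\tau$, use the points $0,\Lambda,\dots,k\Lambda$;
- in $\theta$, use $\theta_0,\dots,\theta_k$;
- in $r$, cut $[0,\rho]$ into $\Lambda$ equal cells and use $k$ Gauss–Legendre points in each.

By (6), (9), (10) and Taylor's formula, each interpolation error is at most $C_k(\Lambda^{-k}+(\Lambda/b)^k)\sqrt d$ in $L^2$. So is the error in $\psi_j'(0)$. This bound remains negligible after multiplication by $C_k\Lambda^2/s$.

The nodes are $Y$, the $X_j$, the $\chi_j(\theta_l)$, and the values of $x_r^j$ and $x_r^{jl}$ at the grid points. There are at most $C_k\Lambda\le\Lambda^2$ of them.

Substitute the five displayed lines into one another, from top to bottom. This gives (i), with $p_a\in[0,\rho]$ and absolute coefficient sum at most $C_k\Lambda^2/s$. Returning to the original units multiplies this sum by $\eta$, which gives the bound $\Lambda^3/b$.

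For (ii), take $G'=G_{\tau=1}$. Then $sG+\int_0^1F_\tau\,d\tau=g_1(Y)+sG'$. Interpolating $F_\tau$ gives $w_j=\int_0^1\ell_j(\tau/\Lambda)\,d\tau$, where $\ell_j$ is the Lagrange basis on $\{0,\dots,k\}$. These weights sum to one. For $j\ge1$ we have $\ell_j(0)=0$, so $\sum_{j\ge1}|w_j|\le C_k/\Lambda\le\lambda$.

Finally, (iii) is the third line with $j=0$ and $r=\rho$, because Gauss–Legendre weights are positive. ∎

## 4. A conditional sampler that averages correctly placed gradients

A *circuit* takes an input vector and a seed $\omega$, which is a finite list of independent standard Gaussian vectors. It uses vector additions, multiplications by fixed scalars, and evaluations of $\nabla U$. Its *size* is the number of these operations.

For a random output depending on $y$ and a target law depending on $y$, let $\mathcal W_\eta$ denote the $L^2(\pi_\eta(dy))$ norm of their $W_2$ distance.

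A *mean circuit* with scale $\eta$, input noise $\sigma$, output noise $s$ and error $e$ is a circuit of the form

$$S(u,\omega)=s\,\Xi(\omega)+\sum_vc_v\nabla U(P_v(u,\omega)),$$

where $\Xi\sim\gamma$ is a linear combination of seed vectors and the following hold.

- **(M1)** We have $\sum c_v=1$ and $\sum|c_v|=1+o(1)$. Each map $u\mapsto P_v(u,\omega)-u$ is $o(1)$-Lipschitz, uniformly in $v,\omega$.
- **(M2)** On input $u=y+\sigma\xi$, $\ \mathcal W_\eta\big(S,\mathcal N(g_\eta(y),s^2I)\big)\le e$.
- **(M3)** On the same input, $\ \sum_v|c_v|\,\mathcal W_\eta\big(P_v,\mathsf p_{0|\eta}(y)\big)\le e$.

By (M1), $S$ and all $P_v$ are 2-Lipschitz in $u$.

If $\sigma\le\sqrt\eta$, the *trivial circuit* $s\Xi+\nabla U(u)$ has error at most $2\sqrt{\eta d}$. Indeed, $\|Y_\eta+\sigma\xi-X\|_{L^2}\le2\sqrt{\eta d}$ gives (M3), and conditional Jensen gives (M2).

Define $A_0=B_0=1$ and

$$n_i=\Lambda^{2i+3},\quad A_{i+1}=2\sqrt{n_i}\,A_i,\quad B_{i+1}=4\Lambda^3A_{i+1}B_i,\quad e_i=2\sqrt d\,D^{-i\nu/4}.$$

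For fixed $i$, the numbers $n_i,A_i,B_i$ are mild. Put

$$\sigma_i(t)=\sqrt t/A_i,\qquad s_i(t)=B_iD^{\nu/2}\sqrt t,\qquad\vartheta=D^{-\nu/3}.$$

**Proposition 6.** For each fixed $i\ge0$ and every $t\le D^{-\nu}$, there is a mean circuit $S_t^i$ of mild size with scale $t$, noises $\sigma_i(t)$ and $s_i(t)$, and error $e_i$.

The proof is by induction on $i$. We first show that circuits of level $i$ can solve the system of Proposition 5.

**Lemma 7.** Assume Proposition 6 for $i$. In Proposition 5, let $\frac12B_{i+1}D^{\nu/2}\le b\le B_{i+1}D^{\nu/2}$. Choose $\sigma_a=\sigma_i(t_a)$ for each node. For the nodes $X_0,\dots,X_k$, the smaller choice $\sigma_a=\sigma_{i+1}(\eta/2)$ is also allowed.

There is a circuit of mild size which, on input $u=Y+\sigma_{i+1}(\eta)\xi$, returns $G$, $\bar u=Y+\sqrt{\eta/2}\,Z$, and vectors $\hat X_a$. The $\hat X_a$ are independent given $(Y,Z,G)$, and

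$$\Big\|W_2\big(\operatorname{Law}(\hat X_a\mid Y,Z,G),\ \mathcal N(X_a,\sigma_a^2I)\big)\Big\|_{L^2}\le3\vartheta e_i. \tag{11}$$

Each $\hat X_a-u$ is $3\vartheta$-Lipschitz in $u$. The vectors $G$ and $\bar u-u$ are linear in the seed.

*Proof.* Write $\sigma=\sigma_{i+1}(\eta)$ and $n=n_i$. Form the copies

$$u_l=u+\sigma\sqrt n\,\Big(\omega_l-\frac1n\sum_{l'\le n}\omega_{l'}\Big),\qquad1\le l\le n.$$

Computing covariances shows that, given $Y$, they are independent with law $\mathcal N(Y,n\sigma^2I)$. Here $n\sigma^2=\eta/(4A_i^2)$.

Add fresh noise to $u_1$ to raise its variance to $\eta/2$, and call the result $\bar u$. This defines $Z$. Let $G$ be a fresh seed vector.

Define recursive calls by

$$\hat X_a^{(r)}=(1-\sqrt2p_a)u_l+\sqrt2p_a\bar u+\sqrt\eta\,p_a'G+\sum_{a'}m_{aa'}S_{t_{a'}}^i\big(\hat X_{a'}^{(r-1)}\big)+\text{padding},$$

omitting the sum when $r=0$. Every call uses a new copy $u_l$ with $l\ge2$, new seeds and new subcalls. The padding is an independent Gaussian vector whose variance raises

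$$(1-\sqrt2p_a)^2n\sigma^2+\sum_{a'}m_{aa'}^2s_i(t_{a'})^2 \tag{12}$$

to $\sigma_i(t_a)^2$ in inner calls, and to $\sigma_a^2$ in outermost calls. The sum in (12) is also omitted when $r=0$.

This padding is possible. The two terms of (12) are at most $\eta/(4A_i^2)$ and $\eta/(4A_{i+1}^2)$, and the first vanishes for $X_0,\dots,X_k$.

Return $\hat X_a=\hat X_a^{(i)}$. There are fewer than $n$ calls, so the size is mild. Distinct outputs are conditionally independent by construction.

Let $\delta_r$ be the largest error of the form (11) at stage $r$. We have $\sum_{a'}|m_{aa'}|\le\vartheta$. Each $X_{a'}$ has law exactly $\pi_{t_{a'}}$, so (M2) applies to it. With Proposition 5(i), this gives

$$\delta_0\le\vartheta\sqrt d+\text{negligible},\qquad\delta_r\le\vartheta(2\delta_{r-1}+e_i)+\text{negligible}.$$

Hence $\delta_i\le3\vartheta e_i$. The Lipschitz constants $l_r$ of $\hat X_a^{(r)}-u$ satisfy $l_0=0$ and $l_r\le2\vartheta(1+l_{r-1})$, so $l_r\le3\vartheta$. ∎

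*Proof of Proposition 6.* The trivial circuit handles $i=0$. Assume the statement for $i$, and set

$$\eta_*=D^{-(i+1)\nu},\qquad b=B_{i+1}D^{\nu/2}\Big(1-\tfrac12\sum_jw_j^2\Big)^{1/2}.$$

For $0\le m\le k$ we define circuits $S_{\eta,m}$ with noises $\sigma_{i+1}(\eta)$ and $s_{i+1}(\eta)$. If $m=0$ or $\eta<\eta_*$, use the trivial circuit. Otherwise apply Lemma 7 with the smaller choice of $\sigma_a$, and put

$$S_{\eta,m}(u)=b\sqrt\eta\,G+w_0S_{\eta/2,m}(\hat X_0)+\sum_{j=1}^kw_jS_{\eta/2,m-1}(\hat X_j), \tag{13}$$

with independent seeds for the subcircuits. The choice of $b$ gives

$$b^2\eta+\sum_jw_j^2s_{i+1}(\eta/2)^2=s_{i+1}(\eta)^2. \tag{14}$$

So (13) has the required form. We show that $S_\eta^{i+1}=S_{\eta,k}$ has the remaining properties.

*Size and (M1).* The recursion tree has depth $J=O(\log D)$. A path takes at most $k$ edges with $j\ge1$. Hence the tree has at most $(J+1)(1+Jk)^k$ vertices, which is mild. The leaf weights sum to one, and their absolute sum is at most $(1+2\lambda)^J=1+o(1)$. Each $P_v-u$ has Lipschitz constant at most $(1+3\vartheta)^J-1=o(1)$.

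*Errors.* Condition on $(Y,Z,G)$ and use (11).

For (M2), compare the $j$th subcircuit with $\mathcal N(g_{\eta/2}(X_j),s_{i+1}(\eta/2)^2I)$. Sum over $j$ and average over $(Z,G)$. By Proposition 5(ii) and (14), the comparison law is negligibly far from $\mathcal N(g_\eta(Y),s_{i+1}(\eta)^2I)$.

For (M3), compare the points $P_v$ of the $j$th subcircuit with $\mathsf p_{0|\eta/2}(X_j)$. Averaging this law over $(Z,G)$ gives exactly $\mathsf p_{0|\eta}(Y)$.

In both cases,

$$\text{error of (13)}\le\sum_j|w_j|\,\big(\text{error of subcircuit }j+6\vartheta e_i\big)+\text{negligible}.$$

The leaves with $m=0$ have total absolute weight at most $2(J\lambda)^k$. Unrolling the recursion bounds the error by

$$O(J\vartheta e_i)+4\sqrt{\eta_*d}+4(J\lambda)^k\sqrt d\le e_{i+1}$$

for large $D$. ∎

**Proposition 8 (conditional sampler).** Fix $K$. For $D^{-K}\le\eta\le D^{-\nu}$ and $h=\eta/4$, there is a circuit of mild size

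$$T_\eta(y,z,\omega)=y+\sqrt h\,z-h\sum_vc_v\nabla U(P_v(y,z,\omega)) \tag{15}$$

whose weights and points satisfy (M1) in the variable $y$. When $z\sim\gamma$, each of the following functions of $y$ has $L^2(\pi_\eta)$ norm at most $D^{-K}$:

$$W_2\big(T_\eta,\mathsf p_{\eta-h|\eta}(y)\big),\qquad\operatorname{TV}\big(T_\eta,\mathsf p_{\eta-h|\eta}(y)\big),\qquad\sum_v|c_v|\,W_2\big(P_v,\mathsf p_{0|\eta}(y)\big). \tag{16}$$

*Proof.* Take a large fixed $i$. Apply Lemma 7 to $u=y+\sigma_{i+1}(\eta)\xi$, with $\sigma_a=\sigma_i(t_a)$ and with $\xi$ included in the seed. Put

$$T_\eta=\tfrac12(y+\bar u)-h\sum_aq_aS_{t_a}^i(\hat X_a)+\text{padding}.$$

The padding has variance $\eta/8-h^2\sum_aq_a^2s_i(t_a)^2$, which is at least $\eta/16$ for large $D$.

By (11), (M2) and Proposition 5(iii), the law of $T_\eta$ given $(Y,Z,G)$ is within root mean square $W_2$ distance $Ce_i$ of

$$\mathcal N\big(\tfrac12(Y+X_0),\tfrac\eta8I\big).$$

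This is the law of the midpoint of a Brownian bridge from $X_0$ at time $\eta/2$ to $Y$ at time $\eta$. Its average over $(Z,G)$ is therefore $\mathsf p_{3\eta/4|\eta}(Y)$. This bounds the first quantity in (16) by $Ce_i$.

Making the same comparison before adding the last $\eta/16$ of padding variance bounds the second quantity by $Ce_i/\sqrt\eta$. The third is at most $Ce_i$, by (11), (M3) and the conditional laws in Proposition 5(iii). Choose $i$ so that all three bounds are at most $D^{-K}$. Property (M1) is inherited because $q$ is a probability vector.

It remains to expose $z$. Apart from $y$ and the gradient terms, $T_\eta$ consists of $\frac12(\bar u-y)$, the terms $\Xi$ of the outer mean circuits, and the padding. These are independent linear combinations of seed vectors, with total variance $\eta/8+\eta/8=h$. So their sum is $\sqrt h\sum_l\beta_l\omega_l$ with $\sum\beta_l^2=1$.

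Replace each $\omega_l$ by $\omega_l+\beta_l(z-\sum_{l'}\beta_{l'}\omega_{l'})$. For independent $z\sim\gamma$, this preserves the law of the seed, and it gives (15). ∎

## 5. Acceleration by reusing the residual

Set $\eta=D^{-\nu}$, $h=\eta/4$ and $\varrho=\sqrt{h\alpha/2}$. From a state $(y,z)$, one step of our chain is:

1. Compute $x=T_\eta(y,z,\omega)$ with a fresh $\omega$.
2. Set $z'=(x-y)/\sqrt h$ and $y'=x+\sqrt h\,\xi$.
3. With probability $\varrho$, replace $z'$ by a fresh Gaussian vector.

We compare it with an *ideal chain*, used only in the analysis, in which the first operation is replaced by the following kernel.

**Lemma 9.** Let $K\ge12$ in Proposition 8. There is a kernel $(y,z)\mapsto x$ such that, for every $y$ and for $z\sim\gamma$,

$$x\sim\mathsf p_{\eta-h|\eta}(y),\qquad\operatorname{Cov}(x-\sqrt h\,z)\preceq Ch^2\,\nabla^2V_\eta(y). \tag{17}$$

For $(y,z)\sim\pi_\eta\otimes\gamma$, it can be coupled to agree with $T_\eta$ except with probability $4D^{-K/2}$.

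*Proof.* Call $y$ good if the three quantities in (16) are at most $D^{-K/2}$. The other points have $\pi_\eta$-measure at most $3D^{-K/2}$. Fix a unit vector $e$, and write sd for standard deviation at fixed $y$.

Suppose $y$ is good. By (15) and the triangle inequality,

$$\operatorname{sd}\big(e\cdot(T_\eta-\sqrt hz)\big)\le h\Big(2\sqrt{e^\top\Sigma_\eta(y)e}+D^{-K/2}\Big).$$

Obtain $x$ from $T_\eta$ by maximal coupling with $\mathsf p_{\eta-h|\eta}(y)$. The event $\mathcal B=\{x\ne T_\eta\}$ has probability at most $D^{-K/2}$.

Let $\phi(u)=e\cdot(u-\mathbb Ex)$. The law of $x$ has Poincaré constant at most $h$, so $\mathbb E\phi(x)^4\le5h^2$. Hence $\mathbb E[\phi(x)^2;\mathcal B]\le CD^{-K/4}$. The $W_2$ bound gives

$$\mathbb E[\phi(T_\eta)^2-\phi(x)^2;\mathcal B]=\mathbb E\phi(T_\eta)^2-\mathbb E\phi(x)^2\le CD^{-K/2}.$$

Therefore $\mathbb E|e\cdot(x-T_\eta)|^2\le CD^{-K/4}\le Ch^2\alpha$. Lemma 4 now gives (17).

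If $y$ is not good, use the exact transport (5), in the original units, with $z_0=z$:

$$x=y+\sqrt h\,z-\sqrt h\int_0^{\sqrt h}g_{\eta-r^2}(x_r)\,dr,\qquad x_r\sim\mathsf p_{\eta-r^2|\eta}(y).$$

By the law of total covariance, each integrand has covariance at most $\Sigma_\eta(y)$. So (17) holds here too. ∎

**Proposition 10.** The ideal chain preserves $\pi_\eta\otimes\gamma$. On mean-zero functions in $L^2(\pi_\eta\otimes\gamma)$, its Markov operator satisfies $\|\mathsf Q^n\|\le2e^{-c\varrho n}$, with $c>0$ universal.

*Proof.* Measure lengths in units of $\sqrt h$, and write $V$ for the rescaled $V_\eta$. Then $\nabla^2V\succeq\varrho^2I$.

Start from $(y,z)\sim e^{-V}\otimes\gamma$ and perform operations 1 and 2. By (17), $(x,y)$ has the law of the rescaled pair $(Y_{\eta-h},Y_\eta)$. So $x$, $z'=x-y$ and $\xi$ are independent, and $z'\sim\gamma$. This proves invariance. It also shows that, given $x$, the points $y=x-z'$ and $y'=x+\xi$ are independent with law $\mathcal N(x,I)$. Differentiating the Gaussian convolution and using (17),

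$$\mathbb E[z'-z\mid y]=-\nabla V(y),\qquad\operatorname{Cov}(z'-z\mid y)\preceq C\nabla^2V(y). \tag{18}$$

Let $\mathsf P$ be the Markov operator of operations 1 and 2, and let $\Pi$ average over $z$. Then $\mathsf Q=\mathsf P\mathsf R$, where $\mathsf R=\Pi+(1-\varrho)(1-\Pi)$. Define the seminorm

$$[\phi]=\big(\|\phi\|^2-\|\mathsf P\phi\|^2\big)^{1/2}\le\|\phi\|.$$

For a function $u$ of $y$ alone, the Gaussian Poincaré inequality and Jensen's inequality give

$$\mathbb E|u(y')-u(y)|^2=2\,\mathbb E\operatorname{Var}(u(y')\mid x)\le2\min\big(\|\nabla u\|^2,[u]^2\big). \tag{19}$$

**Step 1: the corrector.** Let $\mathcal L=-\Delta+\nabla V\cdot\nabla$ and $\mathsf Ju(y,z)=z\cdot\nabla u(y)$. On mean-zero functions, $\mathcal L\ge\varrho^2$, and $\mathsf J\mathcal L^{-1/2}$ is an isometry. We have

$$\mathsf Ju(y',z')-\mathsf Ju(y,z)=-\mathcal Lu(y)+r_1+r_2, \tag{20}$$

where

$$r_1=z'\cdot(\nabla u(y')-\nabla u(y))-\Delta u(y),\qquad r_2=(z'-z+\nabla V(y))\cdot\nabla u(y).$$

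Given $(x,\xi)$, $r_1$ is the Gaussian divergence $\nabla_{z'}^*$ of the field $\nabla u(x+\xi)-\nabla u(x-z')$. Hence $\mathbb E[r_1\mid y']=0$ and, using (19), $\|r_1\|^2\le3\|\nabla^2u\|^2$.

By (18), $\mathbb E[r_2\mid y]=0$ and $\|r_2\|^2\le C\,\mathbb E[\nabla u^\top\nabla^2V\nabla u]$. Bochner's identity

$$\|\mathcal Lu\|^2=\|\nabla^2u\|^2+\mathbb E[\nabla u^\top\nabla^2V\nabla u]$$

therefore gives $\|r_1\|+\|r_2\|\le C\|\mathcal Lu\|$. These facts extend from $C_c^\infty$, which is a core, to the domain of $\mathcal L$.

Put $w=\mathcal Lu$. Conditioning (20) on $(y',z')$ gives

$$\|(\mathsf P^*-1)\mathsf Ju\|\le C\|w\|. \tag{21}$$

Multiplying (20) by $w(y')$ and taking expectations gives

$$\begin{aligned}\langle\mathsf Pw,\mathsf Ju\rangle&=\mathbb E[w(y')(w(y)-r_2)]\\&=\|w\|^2+\mathbb E[(w(y')-w(y))(w(y)-r_2)]\ \ge\ \|w\|^2-C[w]\,\|w\|.\end{aligned} \tag{22}$$

**Step 2: the cross term.** For mean-zero $\phi$, write $w=\Pi\phi$, $\psi=\phi-w$ and $u=\mathcal L^{-1}w$. Define

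$$B(\phi)=\langle\psi,\mathsf Ju\rangle,\qquad\text{so that}\qquad\varrho\,|B(\phi)|\le\|\psi\|\,\|w\|.$$

Put $a=\|\psi\|+[\phi]$. Then $[w]\le a$. Decompose $\mathsf P\phi=w'+\psi'$ in the same way. Since $\psi'=(1-\Pi)(\mathsf P\psi+(\mathsf P-1)w)$, (19) gives $\|\psi'\|\le Ca$. Now

$$B(\mathsf P\phi)-B(\phi)=\langle\mathsf Pw,\mathsf Ju\rangle+\langle\psi,(\mathsf P^*-1)\mathsf Ju\rangle+\langle\psi',\mathsf J\mathcal L^{-1}(w'-w)\rangle.$$

By (21) and (22), the first two terms sum to at least $\|w\|^2-Ca\|w\|$.

For the third, let $q=\mathcal L^{-1/2}(\mathsf J\mathcal L^{-1/2})^*\psi'$. This is a function of $y$ with $\|\nabla q\|\le\|\psi'\|$. Since $(y,y')$ is exchangeable, the third term equals

$$\langle q,(\mathsf P-1)\phi\rangle=\langle(\mathsf P^*-1)q,\psi\rangle-\tfrac12\mathbb E[(q(y')-q(y))(w(y')-w(y))].$$

By (19), its absolute value is at most $Ca^2$. We conclude that

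$$B(\mathsf P\phi)-B(\phi)\ge\tfrac12\|w\|^2-C\big(\|\psi\|^2+[\phi]^2\big). \tag{23}$$

**Step 3: contraction.** Apply (23) to $\mathsf R\phi=w+(1-\varrho)\psi$, and use $B(\mathsf R\phi)-B(\phi)=-\varrho B(\phi)$. For a universal $C'\ge1$,

$$\begin{aligned}B(\mathsf Q\phi)-B(\phi)&\ge\tfrac14\|w\|^2-C'\big(\|\psi\|^2+[\mathsf R\phi]^2\big),\\ \|\phi\|^2-\|\mathsf Q\phi\|^2&\ge\varrho\|\psi\|^2+[\mathsf R\phi]^2.\end{aligned}$$

The functional $\mathcal E(\phi)=\|\phi\|^2-\frac\varrho{2C'}B(\phi)$ lies between $\frac34\|\phi\|^2$ and $\frac54\|\phi\|^2$. The last two inequalities give $\mathcal E(\phi)-\mathcal E(\mathsf Q\phi)\ge\frac\varrho{8C'}\|\phi\|^2$. Iterating proves the claim. ∎

## 6. Proofs of Theorems 1 and 2

In this section Proposition 8 is used with a fixed exponent $K'$, taken large in terms of $K$. To *descend* from scale $\eta=D^{-\nu}$ means to apply $T_t$, with fresh $(z,\omega)$, for $t=\eta,\frac34\eta,(\frac34)^2\eta,\dots$, until the scale falls below $D^{-K'}$. This takes $O(\log D)$ calls.

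**Lemma 11.** Fix $K$. There are Markov kernels $\hat{\mathsf M}$ and $\mathsf M$ on $\mathbb R^d$ such that:

- $\hat{\mathsf M}$ can be run with at most $\sqrt\kappa\,D^\nu$ operations;
- $\mathsf M$ preserves $\pi$ and has norm at most $1/2$ on mean-zero functions in $L^2(\pi)$;
- $\int\operatorname{TV}(\hat{\mathsf M}(x,\cdot),\mathsf M(x,\cdot))\,\pi(dx)\le D^{-K}$.

*Proof.* To run $\hat{\mathsf M}$ from $x$, set $y=x+\sqrt\eta\,\xi$ and draw $z\sim\gamma$. Run the chain of Section 5 for $\lceil C/\varrho\rceil=O(\sqrt\kappa\,D^{\nu/2})$ steps. Then descend to a scale $t<D^{-K'}$ and add $\mathcal N(0,tI)$ noise.

Define $\mathsf M$ in the same way, using the ideal chain, the exact kernels $\mathsf p_{3t/4|t}$, and finally $\mathsf p_{0|t}$. Each stage maps its reference law to the next one, so it acts as a mean-preserving contraction in $L^2$. Proposition 10 gives the norm bound.

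Start from $x\sim\pi$ and couple the two procedures stage by stage. Lemma 9 and (16) bound the probability of a first disagreement at every stage but the last. For the last stage,

$$\mathbb E\operatorname{KL}\big(\mathsf p_{0|t}(Y_t)\,\|\,\mathcal N(Y_t,tI)\big)=\mathbb E\log\frac{\pi(X)}{\pi_t(Y_t)}\le\mathbb E[U(Y_t)-U(X)]\le\frac{td}2,$$

where the first inequality uses $\operatorname{KL}(\pi_t\|\pi)\ge0$. Pinsker's inequality and a union bound finish the proof. ∎

**Proof of Theorem 2.** Take $D=\max(D_0,d\kappa\Gamma/\delta)$, with $D_0$ large depending on $\nu$, and take $K=6$. Run $\hat{\mathsf M}$ for $n=\lceil\log_2(2\sqrt\Gamma/\delta)\rceil$ steps.

Each law $\mu_0\mathsf M^j$ has a density of $L^2(\pi)$ norm at most $\sqrt\Gamma$. By Cauchy–Schwarz, replacing $\mathsf M$ by $\hat{\mathsf M}$ costs at most $\sqrt{\Gamma D^{-K}}$ in total variation per step. The total error is at most $2^{-n}\sqrt\Gamma+n\sqrt{\Gamma D^{-K}}\le\delta$. The cost is at most $\sqrt\kappa\,D^{2\nu}$, and $\nu$ was arbitrary. ∎

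Theorem 1 also needs a first sample. The query bound in the next lemma is known [5, 6]. We include a short proof, which also counts vector operations.

**Lemma 12.** Fix $K$. Starting from $x_0$, one can sample from $\pi$ within total variation $D^{-K}$ using at most $\kappa D^{2\nu}$ operations.

*Proof.* First suppose $\frac12I\preceq\nabla^2U\preceq I$. By (15) and (M1), the Jacobian of $y\mapsto T_t$ is $I-\frac t4(\bar H+o(1))$, where $\bar H$ is a convex combination of Hessians. So $T_t$ is a $(1-t/16)$-contraction for every seed.

Iterate $y\mapsto T_\eta(y,z,\omega)+\sqrt h\,\xi$ with fresh $(z,\omega,\xi)$. This kernel contracts $W_2$ by $1-\eta/16$, and it moves $\pi_\eta$ by at most $D^{-K'}$. Run it for $O(\eta^{-1}\log D)$ steps from any $y_0$, then descend. Each descent step adds at most $D^{-K'}$ to the error, and $W_2(\pi_t,\pi)\le\sqrt{td}$. For any fixed $K''$, we thus reach $W_2$ error $D^{-K''}(1+|y_0-x_*|)$ at cost $D^{\nu+o(1)}$.

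For general $U$, use the proximal sampler: set $y=x+\xi$, then draw $x'\sim\mathsf p_{0|1}(y)$. This conditional law has a potential with Hessian between $(1+\alpha)I$ and $2I$. Its mode is within $|\nabla U(y)|\le|y-x_*|$ of $y$. After rescaling, the previous paragraph implements the draw.

Synchronous coupling of Langevin diffusions gives $W_2(\mathsf p_{0|1}(y),\mathsf p_{0|1}(\tilde y))\le|y-\tilde y|/(1+\alpha)$. The $W_2$ distances $\Delta_n$ from the implemented chain to $\pi$ therefore satisfy

$$\Delta_0\le2D,\qquad\Delta_{n+1}\le\frac{\Delta_n}{1+\alpha}+CD^{-K''}(\Delta_n+D).$$

After $O(\kappa\log D)$ steps, $\Delta_n\le CD^{2-K''}$.

Finally, add $\mathcal N(0,tI)$ noise with $t=D^{-K''}$. Since $\operatorname{KL}(\pi\|\pi(\cdot-a))\le|a|^2/2$, we have $\operatorname{TV}(\pi_t,\pi)\le\sqrt{td}$. The total variation error is at most $\Delta_n/\sqrt t+\sqrt{td}$, which is at most $D^{-K}$ for large $K''$. ∎

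**Proof of Theorem 1.** Take $D=\max(D_0,d\kappa/\varepsilon)$, $K=6$ and $n=\lceil4\varepsilon^{-2}\rceil$. Draw a first point by Lemma 12, and generate $n-1$ further points with $\hat{\mathsf M}$. Average $f$ over these points. Let $\hat f$ be the projection of this average onto the interval $f(x_0)\pm2\sqrt{d\kappa}$, which contains $\pi(f)$.

Except with probability $nD^{-K}$, the points can be coupled to agree with a stationary $\mathsf M$-chain. For that chain, the average is unbiased and has variance at most $3\operatorname{Var}_\pi(f)/n\le3\kappa/n$. Hence

$$\mathbb E|\hat f-\pi(f)|^2\le\tfrac34\kappa\varepsilon^2+16\,d\kappa\,nD^{-6}\le\kappa\varepsilon^2=\varepsilon^2/\alpha.$$

The cost is at most $\kappa D^{2\nu}+n\sqrt\kappa\,D^\nu$, and $\nu$ was arbitrary. ∎

The subpolynomial factor in Theorem 2 cannot be replaced by a polylogarithmic one. Zhou and Suzuki [7] prove a warm-start lower bound of $\exp(\Omega(\log^{1/3}d))$ for $\kappa=2$.

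## 7. Proof of Theorem 3

Rescale so that $\alpha=1$. The notation in this section is independent of the previous ones. Put

$$\lambda=\frac{\kappa-1}{16d},\qquad\tau=\sqrt{d/\lambda}=\frac{4d}{\sqrt{\kappa-1}},\qquad q=\lceil4000\,\varepsilon\sqrt\tau\rceil.$$

If $d\ge C\kappa\varepsilon^{-2}$ with $C$ large, then $\lambda\le1/4$, $\varepsilon\sqrt\tau\ge\kappa^{1/4}$ and $q+1\le\min(d,\tau)$.

For $m\in\{d,d+q\}$, let $X$ be a $d\times m$ standard Gaussian matrix, and set

$$W=XX^\top,\qquad A=I+\lambda W,\qquad U(x)=\tfrac12x^\top Ax.$$

With probability at least $1-e^{-d}$ we have $\|X\|_{\rm op}\le4\sqrt d$, and then $I\preceq A\preceq\kappa I$. We show that an accurate estimator distinguishes the two values of $m$, and that few queries cannot.

**Step 1: the expectations are separated.** Let $T=\operatorname{tr}A^{-1}$ and $t=\mathbb ET$. Since $|\nabla_XT|^2=4\lambda^2\operatorname{tr}(A^{-4}W)\le4\lambda T$, the Gaussian Poincaré inequality gives $\operatorname{Var}T\le4\lambda t$. Gaussian integration by parts gives

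$$\frac{d-t}\lambda=\mathbb E\operatorname{tr}(X^\top A^{-1}X)=\mathbb E\big[mT-T(d-T)-(T-\operatorname{tr}A^{-2})\big].$$

Since $0\le T-\operatorname{tr}A^{-2}\le T$, this can be written as

$$t^2+\beta t=\tau^2,\qquad|\beta-(m-d+1/\lambda)|\le1.$$

We have $0\le\beta\le5\tau$, so $\tau/6\le t\le\tau$. Use subscripts 0 and 1 for $m=d$ and $m=d+q$. Then

$$q-2\le\beta_1-\beta_0=(t_0-t_1)\Big(1+\frac{\tau^2}{t_0t_1}\Big).$$

The last factor is at most 37, so $t_0-t_1\ge q/40$.

Also $\operatorname{Var}T\le4\lambda\tau\le\sqrt\kappa$. By Chebyshev's inequality, $|T-t|\le q/200$ with probability at least $0.99$. For $f(x)=|x|$, the Poincaré inequality for $\pi$ gives $T-1\le\pi(f)^2\le T$. So, with probability at least $0.99$ in each case,

$$\pi(f)^2\ge t_0-q/100\quad(m=d),\qquad\pi(f)^2\le t_0-q/50\quad(m=d+q).$$

The square roots of these two thresholds differ by at least $q/(200\sqrt\tau)\ge20\varepsilon$. An estimator satisfying (1) errs by $10\varepsilon$ or more with probability at most $0.01$. It therefore identifies $m$ with probability at least $0.97$ in each case. Hence the two laws of the algorithm's transcript, including its random seed, are at total variation distance at least $0.9$.

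**Step 2: each query reveals little.** Suppose the budget is $n\le d/2$, and fix the random seed. The answer to a query $x$ is determined by $Wx$. By linearity, we may assume that the algorithm makes $n$ orthonormal queries to $W$.

For a unit vector $e$, let $v=X^\top e$, and let $X'$ be the projection of $X$ onto $e^\perp$. Then

$$We=|v|^2e+|v|\zeta,\qquad W=\frac{(We)(We)^\top}{|v|^2}+X'\Big(I-\frac{vv^\top}{|v|^2}\Big)X'^\top,$$

where $\zeta=X'v/|v|$. The following three objects are independent:

- $|v|^2$, which has law $\chi_m^2$;
- $\zeta$, which is standard Gaussian on $e^\perp$;
- the last matrix, which is Wishart on $e^\perp$ with $m-1$ degrees of freedom.

By induction, given the past, the $j$th answer is a function of a $\chi^2_{m-j+1}$ variable and an independent standard Gaussian vector. That function does not depend on $m$.

For $l\ge d/2$, Taylor's formula and $(\log\Gamma)''(x)\le2/x$ for $x\ge1$ give

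$$\operatorname{KL}(\chi_l^2\|\chi_{l+q}^2)=\log\Gamma\big(\tfrac{l+q}2\big)-\log\Gamma\big(\tfrac l2\big)-\tfrac q2(\log\Gamma)'\big(\tfrac l2\big)\le\frac{q^2}d.$$

By the chain rule, the transcripts have relative entropy at most $nq^2/d$. Step 1 and Pinsker's inequality then force $n\ge d/q^2$. This also holds trivially when $n>d/2$. Finally, $d/q^2\ge c\sqrt\kappa\,\varepsilon^{-2}$. ∎

## References

1. M. Egéa, F. Panloup. *Multilevel-Langevin pathwise average for Gibbs approximation.* arXiv, September 2021.
2. N. K. Chada, B. Leimkuhler, D. Paulin, P. A. Whalley. *Unbiased kinetic Langevin Monte Carlo with inexact gradients.* arXiv:2311.05025.
3. F. Chen, S. Chewi, J. Lu, M. S. Zhang. *Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler.* arXiv:2609.06905.
4. B. Yuan, W. Guo, Y. Chen. *Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond.* arXiv:2610.16248.
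5. OpenAI. *Subpolynomial query complexity for well-conditioned log-concave sampling.* Preprint, 26 September 2026, github.com/openai/math.
6. W. Guo, B. Yuan, Y. He, J. Liang, M. Tao, Y. Chen. *Subpolynomial-query proximal sampling beyond log-concavity.* arXiv:2611.03442.
7. H. Zhou, T. Suzuki. *Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities.* arXiv:2611.05813.
8. M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. *The gradient complexity of linear regression.* COLT 2020.
9. S. Chewi, J. de Dios Pont, J. Li, C. Lu, S. Narayanan. *Query lower bounds for log-concave sampling.* arXiv:2304.02599.
10. Y. T. Lee, R. Shen, K. Tian. *Structured logconcave sampling with a restricted Gaussian oracle.* COLT 2021. See also Y. Chen, S. Chewi, A. Salim, A. Wibisono, *Improved analysis for a proximal algorithm for sampling*, COLT 2022.
11. J. Dolbeault, C. Mouhot, C. Schmeiser. *Hypocoercivity for linear kinetic equations conserving mass.* Trans. Amer. Math. Soc. 367 (2015).
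12. Z. Fan, B. Li, J. Lu. *Sharp hypocoercive convergence estimates for underdamped Langevin dynamics via the modified $L^2$ method.* arXiv:2604.10068.
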